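\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\bz}{\mathbf z}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Tp}{\mathrm{Tp}}
\newcommand{\eP}{\mathrm{eP}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\res}{\operatornamewithlimits{Res}}
\newcommand{\sires}{\res_{\bz=\infty}}

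\title[Multiple-point residue formulas]{Multiple-point residue formulas:\\ a short proof and a correction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of Kazarian's sieve formula for the $k$-fold points of a proper stable holomorphic map, together with an iterated residue formula for every residual polynomial. For $k\le 8$ this proves the theorem stated by B\'erczi and Szenes, which identifies the residual polynomials with shifted Thom polynomials of Morin singularities. That theorem cannot be proved in full: we show that it fails for $k=9$, as does the conjecture of Rim\'anyi behind it. In the formula valid for all $k$, the Borel orbit of the curvilinear algebra is replaced by that of the reduced algebra.
\end{abstract}

\maketitle
{\scriptsize\tableofcontents}

\section{Introduction}

Consider a proper holomorphic map $f:M\to N$ of complex manifolds, with $\dim M=m\le n=\dim N$, and put $\ell=n-m$. Let $D_k\subset M^k$ be the closure of the set of $k$-tuples of distinct points having the same image. For generic $f$ it has dimension $n-k\ell$, and it defines the \textit{multipoint classes}
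\[ m_k=\mathrm{pr}_{1*}[D_k]\in H^*(M),\qquad n_k=f_*m_k\in H^*(N). \]
When $\ell>0$, these are $(k-1)!$ and $k!$ times the classes of the $k$-fold loci in the source and the target. We set $n_0=1$. The multipoint problem is to express these classes through $c(f)=c(f^*TN-TM)=1+c_1+c_2+\cdots$.

Kleiman \cite{kl1,kl2} treated maps of corank one, by iteration and by Hilbert schemes. For general maps, Kazarian \cite{kaz03} proposed on topological grounds that $m_k$ and $n_k$ are assembled by a sieve from universal \textit{residual polynomials} $R_q=R_q^\ell$ in the $c_i$. Starting from this sieve, Marangell and Rim\'anyi \cite{mr} obtained for $q\le 7$ the identity
\begin{equation}\label{eq:conj}
R_q^\ell=(-1)^{q-1}(q-1)!\;\Tp^{\ell-1}_{A_{q-1}}.
\end{equation}
Here $\Tp^\kappa_{A_d}$ is the Thom polynomial of the singularity with local algebra $\CC[x]/x^{d+1}$ for maps of codimension $\kappa$. Rim\'anyi's conjecture asserts \eqref{eq:conj} for all $q$.

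The main result of B\'erczi and Szenes \cite[Theorems 1.1 and 1.2]{bs21} states the sieve formula for $n_k$ together with \eqref{eq:conj}, for all $k$ and all stable Thom--Boardman maps. (Its numerical coefficients are printed differently there; we use those of \cite{kaz03,mr}.) Later Ohmoto \cite{ohmoto} proved the existence of universal multisingularity polynomials for algebraic maps. His method, based on operations in algebraic cobordism, does not compute them.

Our aim is a short proof of the theorem of \cite{bs21}. This is impossible at full strength, because \textit{the theorem is false for $k=9$}. We prove a corrected version for all $k$, the original version for $k\le8$, and the failure at $k=9$.

\begin{theorem}\label{thm1}
Let $f:M\to N$ be a proper stable holomorphic map with $\ell\ge0$, and let $k\ge1$. Then, in integral cohomology,
\begin{equation}\label{eq:sieve}
m_k=\sum_{q=1}^k\binom{k-1}{q-1}R_q\cdot f^*n_{k-q},\qquad
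n_k=\sum_{\{\alpha_1,\dots,\alpha_s\}\in\Pi(k)}\ \prod_{i=1}^s f_*R_{|\alpha_i|},
\end{equation}
where $R_1=1$ and
\begin{equation}\label{eq:R}
R^\ell_{d+1}=\sires\frac{P_d(\bz)\prod_{i<j\le d}(z_i-z_j)}{\prod_{i\le j<l\le d}(z_i+z_j-z_l)}\prod_{l=1}^d c\Bigl(\frac1{z_l}\Bigr)z_l^{\ell-1}\,dz_l .
\end{equation}
\end{theorem}

Explanations:
\begin{itemize}
\item $\Pi(k)$ is the set of partitions of $\{1,\dots,k\}$ into nonempty blocks, and $c(1/z)=\sum c_iz^{-i}$.
\item Stability is meant in Mather's sense, for all multigerms. We use only the following consequence of his infinitesimal criterion (see \cite{mn}): for every finite subscheme $Z$ of a fibre $f^{-1}(y)$, the map
\begin{equation}\label{eq:stable}
H^0(Z,TM)\oplus T_yN\to H^0(Z,f^*TN),\qquad (v,w)\mapsto df(v)-w
\end{equation}
is surjective.
\item To compute $\sires$, expand in the region $1\ll|z_1|\ll\dots\ll|z_d|$, extract the coefficient of $(z_1\cdots z_d)^{-1}$, and multiply by $(-1)^d$.
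\item $P_d$ is an integral polynomial depending only on $d$. Let $V=\CC^d$, let $B_d$ be the stabiliser of the flag $V^l=\langle e_l,\dots,e_d\rangle$, and give $e_l$ the weight $-z_l$. Let $\cU_d\subset\Hom(\Sym^2V,V)$ be the space of commutative products for which every $V^l$ is an ideal. Let $\cX_d\subset\cU_d$ be the closure of the $B_d$-orbit of the product $e_ie_j=\delta_{ij}e_i$. Writing $\eP$ for the equivariant Poincar\'e dual,
\begin{equation}\label{eq:P}
P_d=\frac{\eP[\cX_d,\cU_d]}{z_1^{d-1}z_2^{d-2}\cdots z_{d-1}}.
\end{equation}
\end{itemize}

For comparison, the main theorem of \cite{bs12} says that for $\kappa\ge0$
\begin{equation}\label{eq:Tp}
\Tp^\kappa_{A_d}=\sires\frac{(-1)^dQ_d(\bz)\prod_{i<j\le d}(z_i-z_j)}{\prod_{i\le j,\ i+j\le l\le d}(z_i+z_j-z_l)}\prod_{l=1}^d c\Bigl(\frac1{z_l}\Bigr)z_l^{\kappa}\,dz_l .
\end{equation}
Here $Q_d$ is the equivariant dual of the $B_d$-orbit closure of the product $e_ie_j=e_{i+j}$, in the space of products satisfying $V^iV^j\subset V^{i+j}$. For $\kappa=-1$ we take \eqref{eq:Tp} as a definition.

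\begin{theorem}\label{thm2}
The identity \eqref{eq:conj} holds for all $q\le8$ and $\ell\ge0$. Hence the multipoint residue formula of \cite{bs21}, normalised as above, holds for $k\le 8$.
\end{theorem}

\begin{theorem}\label{thm3}
The polynomial $R_9^3$ is not a multiple of $\Tp^2_{A_8}$. Moreover, given any rational numbers $\gamma_\nu$ indexed by the partitions $\nu$ of $9$, there are a projective manifold $M$ of dimension $24$ and a stable Thom--Boardman map $f:M\to\PP^{27}$ such that
\[ n_9\ne\sum_\nu\gamma_\nu\prod_i f_*\Tp^2_{A_{\nu_i-1}}. \]
\end{theorem}

Thus no change of numerical coefficients repairs the statement of \cite{bs21}. We do not determine all pairs $(q,\ell)$ with $q\ge9$ for which \eqref{eq:conj} fails.

We outline the argument and its sources in \S\ref{sec:strategy}. The work for Theorem \ref{thm1} is done in \S\S\ref{sec:nested}--\ref{sec:residue}, and the comparison with Thom polynomials in \S\ref{sec:curv}. The three theorems are deduced in \S\ref{sec:proofs}.

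\section{Overview of the strategy}\label{sec:strategy}

Throughout, $d=k-1$.

\smallskip\noindent\textbf{Step 1: An Euler class.} A finite subscheme lies in a fibre of $f$ exactly when a section of a tautological bundle vanishes, so the multipoint classes are push-forwards of an Euler class. This is also the starting point of \cite{bs21,ohmoto}. The transversality we need follows from \eqref{eq:stable} and the implicit function theorem.

\smallskip\noindent\textbf{Step 2: The sieve.} Replacing $M$ by $s$ disjoint copies of itself raises the generating series of the $n_k$ to the power $s$. We realise these copies as a divisor of $\cO(s)$ in $M\times\PP^1$. The resulting integral is polynomial in $s$, and its value at $s=0$ is the residual class. This step replaces the inclusion--exclusion of Li \cite{li} and Rennemo \cite{rennemo} used in \cite{bs21}. Multiplicativity under disjoint unions is familiar from \cite{egl}, and extrapolation to zero copies is the replica trick of statistical physics.

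\smallskip\noindent\textbf{Step 3: The trace.} At $s=0$ the integrand contains the Euler class of the bundle of functions vanishing at the first point. The trace is a section of the dual bundle, and it vanishes exactly on punctual subschemes. So the residual class is local. The trace plays a similar role in Haiman's work on the plane \cite{haiman}.

\smallskip\noindent\textbf{Step 4: The residue.} The punctual locus lies in a tower of projective bundles, Kazarian's non-associative Hilbert scheme \cite{kaz17} (see also \cite{bm}). Integrating down the tower, as he does, gives \eqref{eq:R}.

\smallskip\noindent\textbf{Step 5: The curvilinear component.} For $k\le8$ the zero cycle of the trace is the curvilinear component. For $k=9$ the algebras with Hilbert function $(1,4,4)$ form a family of the same dimension. We detect them by evaluating at a graded algebra, as in Rim\'anyi's restriction method \cite{rimanyi}.

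\smallskip
Steps 1--4 use only standard properties of Hilbert schemes and characteristic classes. They need no Thom--Boardman strata, normal forms, residue vanishing theorems or cobordism. No result of \cite{bs21}, \cite{kaz03} or \cite{ohmoto} is used in any proof.

\section{Multipoint classes and nested Hilbert schemes}\label{sec:nested}

\subsection{Euler classes with supports}
We use Borel--Moore homology \cite[\S19.1]{fulton}, identified with cohomology on manifolds. Let $E$ be a complex bundle of rank $r$ on a pure-dimensional complex space $Y$. Let $\sigma$ be a continuous section, defined near a closed set $\Gamma$ and vanishing exactly on $\Gamma$. The Thom class of $E$ pulls back to a class $e(E,\sigma)\in H^{2r}(Y,Y\setminus\Gamma)$, and cap product with it maps $H_j(Y)$ to $H_{j-2r}(\Gamma)$.

These classes commute with pull-back and are multiplicative under direct sums. If $\sigma$ is defined on all of $Y$, forgetting the support gives $e(E)=c_r(E)$. Finally,
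\begin{equation}\label{eq:transv}
e(E,\sigma)\cap[Y]=[\Gamma]
\end{equation}
whenever $\Gamma$ is analytic and, at a dense set of points of $\Gamma$, the space $Y$ is smooth and $\sigma$ is smooth with surjective complex linear derivative. Indeed, $\Gamma$ then has pure codimension $r$, and its top homology is freely generated by its components.

\subsection{Families of charts}
Every complex manifold $N$ has holomorphic charts $\log_y:U_y\to T_yN$, depending smoothly on $y\in N$, with $\log_yy=0$ and with derivative the identity at $y$. To see this, take charts $\phi_i$ and a subordinate partition of unity $\chi_i$, and put
\[ \log_yy'=\sum_i\chi_i(y)\,(d_y\phi_i)^{-1}\bigl(\phi_i(y')-\phi_i(y)\bigr) \]
for $(y,y')$ in a small neighbourhood of the diagonal. (Compare the straightenings of \cite{bs21}.)

\subsection{The nested Hilbert scheme}
For a complex manifold $X$, let
\[ Y_k(X)\subset X^k\times\prod_{i=1}^k\Hilb^i(X) \]
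be the closure of the set of \textit{reduced chains}: those $(x_1,\dots,x_k;Z_1,\dots,Z_k)$ with the $x_i$ distinct and $Z_i=\{x_1,\dots,x_i\}$. Locally over $X^k$, charts identify it with the corresponding algebraic variety for affine space. It is proper over $X^k$ and has pure dimension $k\dim X$.

We write $Z_\bullet$ for a point of $Y_k(X)$ and $Z$ for $Z_k$. A bundle $E$ on $X$ gives the tautological bundle $E^{[k]}$ with fibre $H^0(Z,E)$. We put
\[ \cA=\cO_X^{[k]}=\CC\oplus\cB, \]
where $\cB$ is the rank $d$ bundle of functions on $Z$ vanishing at $x_1$.

For a holomorphic map $g:X\to N$, let $\Gamma\subset Y_k(X)\times N$ be the analytic set of pairs $(Z_\bullet,y)$ such that $Z\subset g^{-1}(y)$ as schemes. Near $\Gamma$ we have the section $\sigma(Z_\bullet,y)=(\log_y\circ g)|_Z$ of $\cA\otimes TN$, which vanishes exactly on $\Gamma$. Put
\[ u=e(\cA\otimes TN,\sigma). \]

\begin{proposition}\label{prop:euler}
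Take $g=f$, a proper stable map. Then reduced chains are dense in $\Gamma$, and $u\cap[Y_k(M)\times N]=[\Gamma]$. This class pushes forward to $m_k$ under $x_1$, and to $n_k$ under the projection to $N$.
\end{proposition}

\begin{proof}
Let $(Z_\bullet,y)\in\Gamma$, and fix a chart at $y$. By \eqref{eq:stable} there are holomorphic vector fields $v_j$ near $Z$ and vectors $w_j\in\CC^n$, for $1\le j\le kn$, such that the $df(v_j)-w_j$ form a basis of $\cO_Z^n$. For small $a\in\CC^{kn}$, let $\phi_a$ be the time one flow of $\sum a_jv_j$. For $Z'_\bullet$ near $Z_\bullet$, consider the equation
\[ \Bigl(f\circ\phi_a-y-\sum a_jw_j\Bigr)\Big|_{Z'}=0\quad\text{in }\cO^n_{Z'}. \]
At $Z'=Z$ and $a=0$ it holds, and its derivative in $a$ is invertible. So it has a solution $a(Z')$ which tends to $0$ as $Z'\to Z$. If $Z'_\bullet$ is reduced, then $\phi_{a(Z')}(Z'_\bullet)$ is a reduced chain in a fibre of $f$. These chains tend to $Z_\bullet$, which proves density.

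At a reduced chain, the derivative of $\sigma$ is the surjection \eqref{eq:stable}, so \eqref{eq:transv} applies. The last assertion holds because $\Gamma\to D_k$ is proper and restricts to an isomorphism of dense open subsets.
\end{proof}

\section{The sieve}\label{sec:sieve}

\subsection{Several copies of the source}
Let $X=M\times\PP^1$ and $g=f\circ\mathrm{pr}_M$. Let $Y\subset Y_k(X)$ be the locus where $x_1\in M\times\{0\}$, and let $\pi:Y\to M$ be given by $x_1$. As $\mathrm{PGL}_2$ acts transitively on $\PP^1$, the space $Y$ is a fibre of a locally trivial fibration $Y_k(X)\to\PP^1$. So it has pure dimension $km+d$, and reduced chains are dense in it.

For an integer $s\ge0$, define a rank $d$ bundle on $Y$ by evaluation at $x_1$:
\[ \cB_s=\ker\bigl(\cO_{\PP^1}(s)^{[k]}\to\cO_{\PP^1}(s)|_0\bigr). \]
Thus $\cB_0=\cB$. The support of $u$ is proper over $M$, so we may put
\[ m_k(s)=\pi_*\bigl(u\cap c_d(\cB_s)\cap[Y\times N]\bigr)\in H^{2d\ell}(M). \]
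We use the generating series
\[ \mathbf m=\sum_{k\ge1}m_k\frac{t^{k-1}}{(k-1)!},\qquad
\mathbf m(s)=\sum_{k\ge1}m_k(s)\frac{t^{k-1}}{(k-1)!},\qquad
\mathbf n=\sum_{k\ge0}n_k\frac{t^k}{k!}. \]
The symbols $t^j/j!$ are divided powers, so no denominators are introduced.

\begin{proposition}\label{prop:sieve}
For every $s\ge0$ we have $\mathbf m(s)=\mathbf m\cdot f^*\mathbf n^{\,s-1}$.
\end{proposition}

\begin{proof}
First let $s\ge1$. Choose a section of $\cO_{\PP^1}(s)$ whose zero set $\Sigma$ consists of $s$ distinct points, the first being $0$. It induces a section of $\cB_s$, which vanishes exactly where $Z\subset M\times\Sigma$.

Such a chain $Z_\bullet$ is a limit of reduced chains \textit{inside} $M\times\Sigma$. Indeed, collapsing small discs gives a holomorphic retraction $r$ of a neighbourhood of $M\times\Sigma$ onto $M\times\Sigma$. Since $r$ is the identity on $Z$, it embeds every nearby subscheme. So if reduced chains $Z'_\bullet\in Y$ tend to $Z_\bullet$, then the $r(Z'_\bullet)$ are reduced chains tending to $Z_\bullet$.

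The zero set of our section is therefore
\[ \coprod_{\substack{I_1\sqcup\dots\sqcup I_s=\{1,\dots,k\}\\ 1\in I_1}}Y_{|I_1|}(M)\times\dots\times Y_{|I_s|}(M). \]
Here $I_j$, which may be empty, lists the points on the $j$th copy of $M$. The section is transversal at reduced chains, so by \eqref{eq:transv} these pieces represent $c_d(\cB_s)\cap[Y]$, each with multiplicity one.

On one piece $\sigma$ is a direct sum. Hence $u=u_1\cdots u_s$, where $u_j$ comes from $Y_{|I_j|}(M)\times N$. By Proposition \ref{prop:euler}, integrating out the $j$th factor for $j\ge2$ replaces $u_j$ by the pull-back of $n_{|I_j|}$ from $N$. On the support of $u_1$, the projection to $N$ equals $f\circ x_1$. So the piece contributes $m_{|I_1|}\cdot f^*(n_{|I_2|}\cdots n_{|I_s|})$. Summing over the pieces proves the formula for $s\ge1$.

It remains to pass to $s=0$. The exact sequences
\[ 0\to\cO(s-1)\to\cO(s)^{\oplus2}\to\cO(s+1)\to0 \]
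induce exact sequences of the bundles $\cB_s$. These give $c(\cB_s)=c(\cB_0)(1+\eta)^s$, where $1+\eta=c(\cB_1)/c(\cB_0)$. Thus $m_k(s)$ has the form $\sum_{j\le d}\binom sj b_j$, with $b_j$ independent of $s$. The coefficient of $t^d/d!$ in
\[ \mathbf m\cdot f^*\mathbf n^{\,s-1}=\mathbf m\cdot f^*\mathbf n^{-1}\sum_j\binom sj f^*(\mathbf n-1)^j \]
has the same form. The $(d+1)$st finite difference of such a function vanishes, so its values at $1,\dots,d+1$ determine its value at $0$.
\end{proof}

\subsection{Reduction to the punctual locus}
Define a section $\tr$ of $\cB^*$ by
\[ \tr(b)=\text{trace of multiplication by $b$ on $\cB$}=\sum_{i=2}^kb(x_i). \]
It vanishes exactly on the \textit{punctual locus}, where all $x_i$ equal $x_1$. Indeed, if $x_i\ne x_1$, then the idempotent of $\cO_Z$ at $x_i$ lies in $\cB$ and has positive trace. Put $\tau=e(\cB^*,\tr)$.

Let $T\neq0$ and $F$ be vector spaces, and let $Y(T)\subset Y_k(T)$ be the locus $x_1=0$, so that $Y_k(T)\cong T\times Y(T)$. The punctual locus of $Y(T)$ is compact, so the equivariant integral
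\begin{equation}\label{eq:rho}
\rho_d(T,F)=\int e(\cB\otimes F)\cap\tau\cap[Y(T)]\ \in H^*_{\GL(T)\times\GL(F)}(\pt)
\end{equation}
is defined. We regard it as a characteristic class of pairs of vector bundles.

\begin{proposition}\label{prop:local}
$m_k(0)=(-1)^d\rho_d(TM\oplus\CC,\,f^*TN)$.
\end{proposition}

\begin{proof}
Let $Y_\pt\subset Y$ be the punctual locus, and let $\zeta=\tau\cap[Y]\in H_*(Y_\pt)$. Then $c_d(\cB)\cap[Y]$ is the image of $(-1)^d\zeta$, so we may compute on $Y_\pt\times N$.

Split $\sigma$ according to $\cA\otimes TN=TN\oplus(\cB\otimes TN)$. The first component is $\log_yf(\pi(Z_\bullet))$. Its Euler class is pulled back from the Thom class of the diagonal of $N$, so it takes $\zeta\times[N]$ to the copy of $\zeta$ on the graph of $f\circ\pi$. This graph is already proper over $M$, so we may forget the support of the Euler class of the second component. Hence
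\[ m_k(0)=(-1)^d\pi_*\bigl(e(\cB\otimes\pi^*f^*TN)\cap\tau\cap[Y]\bigr). \]
Now apply the charts $\log_x\times\mathrm{id}$ of $M\times\CC$. They identify a neighbourhood of $Y_\pt$ in $Y$ with a neighbourhood of the punctual locus in the associated bundle over $M$ with fibres $Y(T_xM\oplus\CC)$. This homeomorphism is biholomorphic on fibres and preserves $\cB$ and $\tr$. So the push-forward is the characteristic class \eqref{eq:rho}.
\end{proof}

\section{Residue formula for the punctual integral}\label{sec:residue}

\subsection{The polynomial $P_d$}
Write a product on $V$ as $e_ie_j=\sum_l q_{ij}^le_l$. The space $\cU_d$ has one coordinate direction, of weight $z_i+z_j-z_l$, for each triple $i\le j\le l$. Let $\cN_d\subset\cU_d$ be the subspace of products with $V\cdot V^l\subset V^{l+1}$ for all $l$. It corresponds to the triples $i\le j<l$, so
\[ e(\cU_d/\cN_d)=\prod_{i\le l}z_i=z_1^dz_2^{d-1}\cdots z_d. \]

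The trace of multiplication is an equivariant map $\tr:\cX_d\to V^*$. Its zero set is $\cX_d\cap\cN_d$. Indeed, the products in $\cX_d$ are associative, so each either has a nonzero idempotent or is nilpotent, and in the latter case it lies in $\cN_d$. Put
\[ \zeta_d=e(V^*,\tr)\cap[\cX_d]\in H_*^{B_d}(\cX_d\cap\cN_d). \]

\begin{lemma}\label{lem:P}
$P_d$ is a homogeneous integral polynomial of degree $\dim\cN_d-\binom d2$, and the image of $\zeta_d$ in $H_*^{B_d}(\cN_d)$ is $P_d\cap[\cN_d]$.
\end{lemma}

\begin{proof}
Since $\cN_d$ is a vector space, the image is $P\cap[\cN_d]$ for some integral polynomial $P$. It has the stated degree because $\dim\cX_d=\dim B_d=\binom d2+d$. Pushing on to $\cU_d$ gives $P\cdot e(\cU_d/\cN_d)=z_1\cdots z_d\cdot\eP[\cX_d,\cU_d]$. By \eqref{eq:P}, $P=P_d$.
\end{proof}

\subsection{Integration over a tower of projective bundles}

\begin{proposition}\label{prop:residue}
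If $\dim F-\dim T=\ell-1$, then $(-1)^d\rho_d(T,F)$ is the right-hand side of \eqref{eq:R}, evaluated at $c=c(F-T)$.
\end{proposition}

\begin{proof}
A \textit{frame} at $Z_\bullet\in Y(T)$ is an isomorphism $\cB\cong V$ taking $\ker(\cO_Z\to\cO_{Z_l})$ to $V^l$ for all $l$. A frame gives a product $\mu\in\cU_d$. By restriction of linear functions it also gives a map $\psi:T^*\to V$ whose image generates the algebra $(V,\mu)$. Conversely, each such pair $(\psi,\mu)$ with $\mu$ associative comes from a unique framed chain of subschemes of $T$, namely $Z_l=\Spec(\CC\oplus V/V^l)$.

The chain is reduced exactly when $\mu$ lies in the $B_d$-orbit of $e_ie_j=\delta_{ij}e_i$, as one sees by taking the idempotents at $x_2,\dots,x_k$ as a basis. Taking closures, the principal $B_d$-bundle of frames over $Y(T)$ is the open subset of $\Hom(T^*,V)\times\cX_d$ where $\psi(T^*)$ generates.

A subspace generates a nilpotent algebra if and only if it spans the algebra modulo its square. So the punctual locus of $Y(T)$ is the subset defined by $\mu\in\cX_d$ in
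\[ K_d=\bigl\{(\psi,\mu)\in\Hom(T^*,V)\times\cN_d:\ \psi+\mu:T^*\oplus\Sym^2V\to V\text{ is onto}\bigr\}/B_d. \]
On the frame bundle, $\tau\cap[Y(T)]$ is the pull-back of $\zeta_d$ under the smooth map $(\psi,\mu)\mapsto\mu$. Smooth pull-back commutes with proper push-forward. By Lemma \ref{lem:P}, the image of $\tau\cap[Y(T)]$ in $K_d$ is therefore $P_d(\bz)\cap[K_d]$, where now $z_l=-c_1(V^l/V^{l+1})$. All of this is $\GL(T)$-equivariant.

The space $K_d$ is a tower of projective bundles over $K_0=\pt$. To see this, let $V_l$ be the tautological rank $l$ bundle on $K_l$. Dividing by the last basis vector gives a map $K_l\to K_{l-1}$. A product in $\cN_l$ factors through $\Sym^2V_{l-1}$. So a point of a fibre is a factorisation
\[ T^*\oplus\Sym^2V_{l-1}\twoheadrightarrow V_l\twoheadrightarrow V_{l-1} \]
of the surjection given on $K_{l-1}$, that is, a hyperplane in the kernel $E_l$ of that surjection. Thus $K_l$ is the bundle of lines in $E_l^*$, and $z_l$ is the first Chern class of the tautological line.

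For the lines in a bundle with Chern roots $\epsilon_a$, integration along the fibre sends $\varphi(z)$ to $\res_{z=\infty}\varphi(z)\,dz/\prod_a(\epsilon_a-z)$. Let $\lambda_b$ and $\theta_b$ be the Chern roots of $T$ and $F$. For $E_l^*$ we have
\[ \prod_a(\epsilon_a-z_l)=\frac{\prod_b(\lambda_b-z_l)\prod_{i\le j<l}(z_i+z_j-z_l)}{\prod_{i<l}(z_i-z_l)}. \]
Integrating for $l=d,\dots,1$ in turn gives
\[ \rho_d(T,F)=\sires\frac{P_d(\bz)\prod_{i<j}(z_i-z_j)}{\prod_{i\le j<l}(z_i+z_j-z_l)}\prod_{l=1}^d\frac{\prod_b(\theta_b-z_l)}{\prod_b(\lambda_b-z_l)}\,dz_l. \]
By Lemma \ref{lem:P} the first fraction is homogeneous of degree $0$. Replacing $\bz$ by $-\bz$ in the rational function multiplies the residue by $(-1)^d$, and it turns the last product into $\prod_lz_l^{\ell-1}c(1/z_l)$.
\end{proof}

\begin{example}
We have $\cX_1=\cU_1$, so $P_1=1$. The variety $\cX_2$ is the quadric $(q_{12}^2)^2=q_{11}^1q_{12}^2+q_{11}^2q_{22}^2$, of class $2z_1$, so $P_2=2$. Formula \eqref{eq:R} gives the classical residual polynomials
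\[ R_2=-c_\ell,\qquad R_3=2\Bigl(c_\ell^2+\sum_{i\ge1}2^{i-1}c_{\ell-i}c_{\ell+i}\Bigr). \]
\end{example}

\section{Comparison with the curvilinear component}\label{sec:curv}

\subsection{Two tautological integrals}
Let $p=\dim T$, and let $H(T)\subset\Hilb^k(T)$ be the closure of the set of reduced subschemes containing $0$. The map $Y(T)\to H(T)$ is proper of degree $d!$, and both $\cB$ and $\tr$ are pulled back along it. Hence
\begin{equation}\label{eq:H}
\rho_d(T,F)=d!\int e(\cB\otimes F)\cap\tau\cap[H(T)].
\end{equation}

Let $C(T)\subset H(T)$ be the \textit{curvilinear component}, the closure of the set of subschemes at $0$ with algebra $\CC[x]/x^{d+1}$. Consider the open subset of $H(T)$ where a given linear coordinate $x$ embeds $Z$ in $\CC$. It is an affine space. A point of it consists of a polynomial $x(x^d+a_1x^{d-1}+\dots+a_d)$ and of $p-1$ arbitrary elements of $\cB=\langle x,\dots,x^d\rangle$, the restrictions of the other coordinates.

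The components $\tr(x),\dots,\tr(x^d)$ of $\tr$ are power sums of the roots. By Newton's identities they can replace $a_1,\dots,a_d$ as coordinates. Thus $C(T)$ is irreducible of dimension $d(p-1)$, and $\tr$ vanishes transversally at its general point.

For $\kappa=\dim F-\dim T\ge0$ we have the standard description (see \cite{bs12,fr})
\begin{equation}\label{eq:C}
\Tp^\kappa_{A_d}\bigl(c(F-T)\bigr)=\int_{C(T)}e(\cB\otimes F).
\end{equation}
Indeed, let $J$ be the space of jets $(T,0)\to(F,0)$ of some order greater than $d$. The Thom polynomial is the equivariant dual of the closure of the $A_d$-locus in $J$. The kernel of the restriction map $J\twoheadrightarrow\cB\otimes F$ is a subbundle of $C(T)\times J$ with class $e(\cB\otimes F)$, and it projects birationally onto this closure.

\subsection{The Hilbert scheme of at most eight points}
We quote two facts about subschemes of $\CC^\epsilon$ which are supported at $0$ and have length $k$ and embedding dimension $\epsilon$.
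\begin{enumerate}
\item For $\epsilon=2$ they form a set of dimension less than $d$. This follows from Brian\c con's theorem \cite{briancon} that the punctual Hilbert scheme of the plane is irreducible.
\item For $\epsilon\ge3$ and $k\le8$, those with a given Hilbert function form a set of dimension less than $d(\epsilon-1)$, except for the Hilbert function $(1,4,3)$. The dimensions are listed in the table accompanying \cite[\S4]{cevv}. The exceptional set is a Grassmannian of dimension $21=d(\epsilon-1)$, and its smoothable members form a divisor in it \cite[Theorem 1.3]{cevv}.
\end{enumerate}

\begin{proposition}\label{prop:eight}
If $k\le8$, then $\tau\cap[H(T)]=[C(T)]$ in the equivariant homology of the punctual locus of $H(T)$.
\end{proposition}

\begin{proof}
A punctual $Z\in H(T)$ of embedding dimension $\epsilon$ is embedded in $\CC^\epsilon$ by some $\epsilon$ of the coordinates, and its image is again smoothable. The other coordinates restrict to elements of $\cB$, and so add at most $d(p-\epsilon)$ parameters. By (1) and (2), the punctual subschemes with $\epsilon\ge2$ form a set of dimension less than $d(p-1)$.

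The class $\tau\cap[H(T)]$ has complex dimension $d(p-1)$, so it is a multiple of $[C(T)]$. The multiplicity is one by transversality.
\end{proof}

\subsection{The Hilbert scheme of nine points}
Now let $k=9$, $T=\CC^4$ and $S=\CC[x_1,\dots,x_4]$. Lower indices on ideals and algebras denote graded pieces. Put
\[ I'=(x_1,x_2)^2\subset\CC[x_1,x_2],\qquad I''=(x_3,x_4)^2\subset\CC[x_3,x_4], \]
and let $\Lambda'$ and $\Lambda''$ be the quotient algebras. Let $I\subset S$ be the ideal generated by $I'$ and $I''$. The algebra $\Lambda=S/I=\Lambda'\otimes\Lambda''$ has Hilbert function $(1,4,4)$. Let $\xi=\Spec\Lambda$.

\begin{lemma}\label{lem:smooth}
The subscheme $\xi$ lies in $H(T)$ and is a smooth point of $\Hilb^9(T)$. As a representation of the diagonal torus,
\[ T_\xi\Hilb^9(T)=\Hom(I_2',\Lambda_1'\oplus\Lambda_2)\oplus\Hom(I_2'',\Lambda_1''\oplus\Lambda_2). \]
\end{lemma}

\begin{proof}
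In each of the two planes, take a triangle with a vertex at $0$ and shrink it by homotheties. The product of the two vertex sets tends to $\xi$. So $\xi\in H(T)$, and $\Hilb^9(T)$ has dimension at least $36$ at $\xi$.

The tangent space at $\xi$ is $\Hom_S(I,\Lambda)$. A module homomorphism $I'\to\Lambda'$ maps $I_2'$ into $\Lambda_1'$, because of the relations $x_2\cdot x_1^2=x_1\cdot x_1x_2$ and $x_1\cdot x_2^2=x_2\cdot x_1x_2$. Hence a homomorphism $I\to\Lambda$ maps $I_2'$ into $\Lambda_1'\otimes\Lambda''=\Lambda_1'\oplus\Lambda_2$, and likewise for $I_2''$. So the tangent space injects into the stated sum, which has dimension $36$.
\end{proof}

\begin{proposition}\label{prop:nine}
Let $\CC^*$ act on $T=\CC^4$ with weight $\lambda$ and on $F=\CC^6$ with weight $2\lambda$. Then
\[ \int_{C(T)}e(\cB\otimes F)=0,\qquad\int e(\cB\otimes F)\cap\tau\cap[H(T)]=144\,\lambda^{24}. \]
\end{proposition}

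\begin{proof}
The ideals $L\oplus S_{\ge3}$, where $L\subset S_2$ has dimension $6$, form a Grassmannian $G\subset\Hilb^9(T)$ of dimension $24$. None of them is curvilinear, and $C(T)$ is irreducible of dimension $8\cdot3=24$. So a general point of $G$ is not in $C(T)$.

A general $L$ generates the ideal $L\oplus S_{\ge3}$, because $L=I_2$ does. Hence a general $L$ does not vanish on any $Z\in C(T)$. Restriction to $Z$ is then an invariant section of $\Hom(L,\cB)\cong\cB\otimes F$ with no zero on $C(T)$. This proves the first equality.

For the second, take $F=I_2^*$ and work with the diagonal torus $(\CC^*)^4$, which contains our $\CC^*$ as the scalars. Its fixed points are the monomial ideals. For a variety $W$ with finitely many fixed points, the localisation theorem gives a unique expansion
\[ [W]=\sum_w\varepsilon_w(W)[w] \]
with rational functions as coefficients, and $\varepsilon_w(W)=1/e(T_wW)$ at smooth points \cite[\S4]{brion}. Our integral is therefore
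\[ \sum_Z\varepsilon_Z(H(T))\,e(\cB_Z^*)\,e(\cB_Z\otimes F). \]
At a fixed point $Z\ne\xi$, the restriction map $I_2\to\cB_Z$ is a nonzero invariant vector of $\cB_Z\otimes F$. So only $\xi$ contributes.

Translation $(Z,v)\mapsto Z+v$ is a proper equivariant map of degree $9$ from $H(T)\times T$ onto the smoothable component of $\Hilb^9(T)$. The only preimage of $\xi$ is $(\xi,0)$. Comparing the coefficients of $[\xi]$ gives
\[ \frac{\varepsilon_\xi(H(T))}{e(T)}=\frac9{e(T_\xi\Hilb^9(T))}. \]
Now $\cB_\xi\otimes F=\Hom(I_2,\Lambda_1\oplus\Lambda_2)$. By Lemma \ref{lem:smooth} the denominator cancels, and the integral is the polynomial
\[ 9\,e(T)\;e(\Lambda_1^*\oplus\Lambda_2^*)\;e\bigl(\Hom(I_2',\Lambda_1'')\oplus\Hom(I_2'',\Lambda_1')\bigr). \]
On the scalars it becomes $9\cdot\lambda^4\cdot\lambda^4(2\lambda)^4\cdot\lambda^{12}=144\,\lambda^{24}$.
\end{proof}

\begin{remark}
Since $G$ is irreducible and passes through the smooth point $\xi$, all its members are smoothable; this is also \cite[Proposition 4.2]{gks}. Let $Z$ be a general member. It is the fibre of a stable germ, namely of a stable unfolding of its six quadrics. By the proof of Proposition \ref{prop:euler}, $Z$ is a limit of sets of nine distinct points in fibres of this germ. Yet $Z$ is not a limit of curvilinear subschemes. This contradicts the inclusion $\mathrm{GHilb}^k_0(f)\subset\mathrm{CHilb}^k(\CC^m)$ asserted in Step~4 of \cite[\S2]{bs21}, on which the argument there depends.
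\end{remark}

\section{Proof of the main theorems}\label{sec:proofs}

\subsection{The multipoint residue formula}

\begin{proof}[Proof of Theorem \ref{thm1}]
The ranks of $f^*TN$ and $TM\oplus\CC$ differ by $\ell-1$, and their difference has total Chern class $c(f)$. So Propositions \ref{prop:local} and \ref{prop:residue} give $m_q(0)=R_q$ for all $q$.

Proposition \ref{prop:sieve} with $s=0$ reads $\mathbf m=\mathbf m(0)\cdot f^*\mathbf n$, which is the first formula of \eqref{eq:sieve}. Applying $f_*$ gives
\[ n_k=\sum_{q=1}^k\binom{k-1}{q-1}f_*R_q\cdot n_{k-q}. \]
The sum over $\Pi(k)$ in \eqref{eq:sieve} satisfies the same recursion, as one sees by separating the block containing $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $q=d+1\le8$, and first let $\ell\ge1$. By \eqref{eq:H}, \eqref{eq:C} and Propositions \ref{prop:residue} and \ref{prop:eight}, the two sides of \eqref{eq:conj} agree at $c=c(F-T)$ whenever $\dim F-\dim T=\ell-1$. For $\dim T$ large, the classes $c_1,\dots,c_{d\ell}$ of $F-T$ are algebraically independent. So the two polynomials are equal.

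In each of \eqref{eq:R} and \eqref{eq:Tp} (with $\kappa=\ell-1$), the value for $\ell=0$ is the coefficient of $c_1^d$ in the value for $\ell=1$. This gives the case $\ell=0$.
\end{proof}

\subsection{A counterexample among projective manifolds}
We use Mather's theorem on generic projections \cite{mather6,mather73}; see also \cite[\S2]{be}. Let $M$ be a projective manifold of dimension $m$. A general linear projection $M\to\PP^n$ is transversal to the Thom--Boardman strata, and it is stable if $(m,n)$ lies in the nice range. For $0\le n-m\le3$ this range is $7m<6n+9$, and it contains $(24,27)$.

\begin{proof}[Proof of Theorem \ref{thm3}]
Combine \eqref{eq:H} and \eqref{eq:C} with Propositions \ref{prop:residue} and \ref{prop:nine}. At $c=(1+2\lambda)^6/(1+\lambda)^4$ they give
\[ R_9^3=8!\cdot144\,\lambda^{24},\qquad\Tp^2_{A_8}=0. \]
This proves the first assertion. In particular, $\Delta=R_9^3-\gamma_{(9)}\Tp^2_{A_8}$ is a nonzero polynomial of weighted degree $24$.

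No nontrivial linear relation among Chern numbers holds for all products of projective spaces of a given dimension \cite[Theorem 16.7]{ms}. Also, $c\mapsto c^{-1}$ is an automorphism of the polynomial ring in the $c_i$. So some product $M$ of projective spaces, of dimension $24$, satisfies
\[ \int_M\Delta\bigl(c(TM)^{-1}\bigr)\ne0. \]
Let $h$ be a very ample class on $M$. For a large integer $a$, embed $M$ by $ah$ and let $f:M\to\PP^{27}$ be a general projection. It is stable and Thom--Boardman, and $c(f)=(1+ah)^{28}/c(TM)$.

If $\Phi$ is a Chern polynomial of degree $j\le24$, then $f_*\Phi$ is a power of the hyperplane class multiplied by
\[ \int_M\Phi\bigl(c(f)\bigr)\,(ah)^{24-j}. \]
This number is a polynomial in $a$, and it vanishes at $a=0$ unless $j=24$. By Theorem \ref{thm1}, the degree of
\[ n_9-\sum_\nu\gamma_\nu\prod_if_*\Tp^2_{A_{\nu_i-1}} \]
is therefore a polynomial in $a$. At $a=0$ all products with more than one factor vanish, so its constant term is $\int_M\Delta(c(TM)^{-1})\neq0$. Hence it is nonzero for all large $a$.
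\end{proof}

\end{document}
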